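\documentclass{article}
\usepackage{amsmath,amssymb}
\addtocounter{section}{-1}
\newtheorem{defi}{Definition}
\newtheorem{nota}{Notations}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\cD}{\overline\Delta}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\pf}{\noindent{\sc Proof} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{On classification of phase functions\\ satisfying Bourgain's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
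Let $\phi(x,\xi)$, $x\in\R^n$, $\xi\in\R^{n-1}$, $n\ge3$, be a phase function of H\"ormander type. Bourgain's condition is an overdetermined nonlinear system which $\phi$ must satisfy if its oscillatory integral operator is to obey the estimates of the restriction conjecture. We find all local $C^\infty$ solutions. They are given by one formula whose data (a totally real submanifold of $\C^n$, a function on it and a hypersurface in it) are subject to no differential equations. We also determine which data give equivalent phases. As applications, we show that algebraic solutions are dense among smooth ones, and we describe the germs of Finsler metrics of scalar flag curvature.
\end{abstract}

\section{Introduction}

H\"ormander \cite{h} asked whether the operators with a nondegenerate phase $\phi(x,\xi)$ satisfy the $L^p$ estimates expected of the Fourier extension operator. Bourgain \cite{bo} found an obstruction in dimension 3. Guo, Wang and Zhang \cite{gwz} extended it to all dimensions, called its vanishing Bourgain's condition, and conjectured that it is the only obstruction.

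The condition is easy to state. Put $v=\nabla_\xi\phi$. For fixed $\xi$ the level sets of $v$ are curves in $\R^n$, and along each of them the Hessian has to move on a straight line:
\begin{equation}\label{pencil}
\nabla^2_\xi\phi=A(\xi,v)+\lambda(x,\xi)B(\xi,v),\qquad \det B\ne0 .
\end{equation}
The phases of the restriction and Bochner--Riesz problems are solutions. Nadjimzadah \cite{n} found the first solutions whose curves cannot be straightened. Guo, Guth, Nadjimzadah, Shen and Zhang \cite{gg} described the case where they can. For the general case, Theorem 1.36 of \cite{gg}, based on an appendix by Tao, replaces (\ref{pencil}) by a system of constraints on a connection and two functions. The authors regard it as a step toward a classification of the solutions, and leave open how to resolve the constraints.

We solve this classification problem for smooth germs in every dimension $n\ge3$. Take a totally real submanifold $N\subset\C^n$ close to a standard one, and a real function $\chi$ on $N$. Join points $x,y\in N$ by the boundary of a holomorphic disc attached to $N$. Let $F$ be a holomorphic function on this disc with $\Im F=\chi$ on the boundary, and set
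\[
\phi(x,y)=\Re F(x)-\Re F(y),
\]
where $y$ runs over a hypersurface of $N$. Theorem \ref{main} says that the nondegenerate functions of this form are, up to equivalence, exactly the solutions.

We give two applications. Truncating the Taylor series of a solution destroys the condition in general. Nevertheless, every smooth solution is a limit of algebraic solutions, which we construct from Cremona transformations (Theorem \ref{alg}). The same formula gives all germs, at a nonzero vector, of smooth Finsler metrics of scalar flag curvature (Theorem \ref{fin}). Earlier descriptions concern special classes, such as metrics with straight geodesics \cite{po}, metrics of constant flag curvature \cite{br}, and Randers metrics with isotropic $S$-curvature \cite{cs}.

The problem is related to Panasyuk's work on Veronese webs \cite{p}. In his terminology the planes $dv=(A+\lambda B)d\xi$ form a generalized Veronese curve of distributions of degree 1. He shows that integrability spreads from a part of such a curve to the whole curve, by lifting it to a larger space where one complex structure governs all its members. In our case $\lambda$ varies along the leaves, and integrability, known on a short real interval, spreads to all complex $\lambda$. The larger space in \cite{p} is the complexification of the manifold, which requires analyticity. We complexify only the parameter. The resulting complex structure degenerates for real $\lambda$, and the main work is to find holomorphic coordinates which remain smooth there.

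Several ideas are borrowed from twistor theory. The construction is a version of those of Penrose \cite{pe} and Ward \cite{w}; for Veronese webs see \cite{z}, and for path geometries \cite{gr}. Discs with totally real boundary were brought into this subject by LeBrun and Mason, who treat structures on compact manifolds \cite{lm}. The complex structure on the open disc bundle appears in \cite{m}. For Riemannian surfaces, coordinates smooth up to the boundary were obtained by Bohr, Monard and Paternain \cite{bmp} with a different method.

Throughout, smooth means $C^\infty$, and $n=k+1\ge3$.

\section{Basic definitions}

\begin{defi}\label{d1}
Let $\phi(x,\xi)$ be a smooth real germ at a point of $\R^n\times\R^k$. Put $v=\nabla_\xi\phi$ and $H=\nabla_\xi^2\phi$. We call $\phi$ nondegenerate if $x\mapsto v$ is a submersion for fixed $\xi$. Its fibres are the $\phi$-curves; let $G(x,\xi)$ be a nonvanishing vector field in $x$ tangent to them. A nondegenerate $\phi$ is a Bourgain phase if $GH$ is invertible and $G^2H$ is everywhere a multiple of $GH$.

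Two germs are equivalent if they differ by separate changes of the variables $x$ and $\xi$ and by a summand $\alpha(x)+\beta(\xi)$.
\end{defi}

\begin{rem}\label{r1}\rm
As noted in \cite{n}, a nondegenerate $\phi$ is a Bourgain phase if and only if (\ref{pencil}) holds with $G\lambda\ne0$. Indeed, the definition says that $GH$ is invertible and has a constant direction along each $\phi$-curve. For $A$ and $B$ one can take the values of $H$ and $GH$ at the point where the curve meets a fixed transversal through the base point. Then $A,B$ are smooth and symmetric, $G\lambda>0$, and $\lambda=0$ at the base point.
\end{rem}

Let $(z,w)$ be the coordinates on $\C\times\C^k$ and $\Delta=\{|z|<1\}$. For $z\ne0$ we write
\[
z=e^{i\zeta},\quad w=e^{i\zeta/2}\omega,\qquad \zeta=\theta+i\tau,\quad\omega=p+iq,
\]
where $(\zeta,\omega)$ is identified with $(\zeta+2\pi,-\omega)$. The small constants $\e_0,\e_1>0$ below depend only on $n$.

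\begin{defi}\label{d2}
Let $h=(h_0,h_1):\R\times\R^k\to\R\times\R^k$ be smooth, with $\|h\|_{C^4}<\e_0$ and $(h_0,h_1)(\theta+2\pi,-p)=(h_0,-h_1)(\theta,p)$. Put
\[
N_h=\{(\tau,q)=h(\theta,p)\}\subset\C^n .
\]
For $m$ in the ball $M=\{|m|<\e_0\}\subset\C^k$, the disc $f_m:\cD\to\C^n$ is the map, holomorphic in $\Delta$, such that
\[
f_m(\p\Delta)\subset N_h,\qquad f_m(0)=(0,m),\qquad \|f_m-(z,0)\|_{C^{1,1/2}}<\e_1,
\]
and whose first component has positive derivative at $0$. We call $f_m(\p\Delta)$ a circle.
\end{defi}

The discs exist and are unique by Lemma \ref{discs} below. The circles are embedded and lie in $\{|p|<1/2\}$.

\begin{defi}\label{d3}
A system of data consists of $N=N_h$, a smooth function $\chi:N\to\R$, a point $m_0\in M$, two different points $x_0,y_0$ of its circle, and a hypersurface germ $\Sigma\subset N$ at $y_0$ transversal to this circle. Let $F_m$ be the holomorphic function on $\Delta$ with $\Im F_m=\chi\circ f_m$ on $\p\Delta$ and $\Re F_m(0)=0$. The phase of the data is the germ at $(x_0,y_0)\in N\times\Sigma$ of
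\begin{equation}\label{formula}
\phi(x,y)=\Re F_m(f_m^{-1}(x))-\Re F_m(f_m^{-1}(y)),
\end{equation}
where $m$ is the point near $m_0$ whose circle contains $x$ and $y$.
\end{defi}

\begin{defi}\label{d4}
Two systems of data are isomorphic if there are germs, along the circle of $m_0$, of a diffeomorphism $\kappa:N\to N'$ and of a smooth real function $e$ with the following properties. The map $\kappa$ sends the base circle, $x_0$, $y_0$ and $\Sigma$ to their counterparts. For all $m$ near $m_0$, the map $\kappa\circ f_m$ is the boundary value of a disc of $N'$ composed with an automorphism of $\Delta$, and $(e+i(\chi'\circ\kappa-\chi))\circ f_m$ extends holomorphically to $\Delta$.
\end{defi}

\begin{rem}\rm
Applying complex conjugation in $\C^n$ and changing the sign of $\chi$ gives the \emph{conjugate} data. They have the same phase, since $f(z),F(z)$ are replaced by $\overline{f(\bar z)},\overline{F(\bar z)}$.
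\end{rem}

\begin{rem}\label{flat}\rm
For $h=0$ we have $N_0=\{|z|=1,\ w=z\bar w\}$, and the discs are
\[
\Psi^0(m,z)=(z,\ m+z\bar m).
\]
Given an invertible real symmetric matrix $Q$, put $\langle X,Y\rangle=X^TQ^{-1}Y$ and $\chi_Q=-\langle p,p\rangle/8$. Introduce the variables
\begin{equation}\label{cayley}
m=Q\xi+iv,\qquad \lambda=i\,\frac{1+z}{1-z},
\end{equation}
so that $m+z\bar m=i(1-z)(v-\lambda Q\xi)$, and $\lambda=-\cot(\theta/2)$ for $z=e^{i\theta}$. Let
\[
L_a^0=\p_{\xi_a}+\lambda\sum_bQ_{ab}\p_{v_b},\qquad F^0=\tfrac12\,\xi\cdot v-\tfrac i4\langle\bar m,m+z\bar m\rangle .
\]
A direct calculation gives $L^0_a\Psi^0=0$, $L_a^0F^0=v_a$, and $\Im F^0=\chi_Q\circ\Psi^0$ for $|z|=1$.
\end{rem}

\section{Main theorem}

The first lemma is a special case of the perturbation theory of attached discs \cite{f,gl}.

\begin{lem}\label{discs}
For suitable $\e_0,\e_1$ the disc $f_m$ exists and is unique. It is smooth in $(m,z)\in M\times\cD$ and depends continuously on $h$ in the $C^\infty$ topology. As $\|h\|_{C^4}\to0$, the disc and its first derivatives in $m$ tend in $C^{1,1/2}$ to those of $\Psi^0(m,\cdot)$.
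\end{lem}

\pf Write $f=(ze^{i\sigma(z)},w(z))$, where $\sigma,w$ are holomorphic of class $C^{1,1/2}$ and $\Re\sigma(0)=0$. At $z=e^{i\theta}$ we have $\zeta=\theta+\sigma$ and $\omega=e^{-i\zeta/2}w$. The equations are
\[
\Im(\zeta,\omega)=h(\Re(\zeta,\omega)),\qquad w(0)=m .
\]
Their linearization at $h=0$, $\sigma=0$, $w=0$ is
\[
(\sigma,w)\mapsto\bigl(\Im\sigma,\ \Im(e^{-i\theta/2}w),\ w(0)\bigr).
\]
For $w=\sum w_jz^j$ the middle entry, an antiperiodic function, prescribes exactly $w_1-\bar w_0$ and the $w_j$ with $j\ge2$. So the linearization is an isomorphism of H\"older spaces, and the implicit function theorem applies.

Discs attached to a smooth totally real submanifold are smooth up to the boundary \cite{ch}. By elliptic regularity the linearization at $f_m$ is invertible in every $C^{j,1/2}$. The implicit function theorem in these spaces gives the remaining assertions. \qed

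The next lemma carries integrability from a real interval to all values of the parameter.

\begin{lem}\label{interp}
Let $A,B$ be smooth $k\times k$ matrix functions of $(\xi,v)$, with $B$ invertible and $k\ge2$. Suppose that the fields
\begin{equation}\label{lax}
L_a=\p_{\xi_a}+\sum_b(A_{ab}+\lambda B_{ab})\p_{v_b}+P_a(\xi,v,\lambda)\p_\lambda,\qquad a=1,\dots,k,
\end{equation}
commute for $\lambda$ in a real interval. Then each $P_a$ is a polynomial in $\lambda$ of degree at most $2$, and the fields commute for all $\lambda\in\C$.
\end{lem}

\pf The $\p_{v_c}$-component of $[L_a,L_b]=0$ shows that $P_aB_{bc}-P_bB_{ac}$ is a polynomial in $\lambda$ of degree at most 2. For $a\ne b$ the rows $a$ and $b$ of $B$ are independent, so $P_a,P_b$ are such polynomials too. Now all components of $[L_a,L_b]$ are polynomials in $\lambda$ which vanish on an interval. \qed

\begin{nota}\rm
Put $\rho=1-|z|$ and $U_r=\{m\in\C^k:|m|<r\}$. A family of tensors depending on $\e$ is $O(\e\rho^\infty)$ if for all $j,l$ its derivatives of order $j$ are bounded by $C_{jl}\,\e\rho^l$. For $2\le s\le3$ let $\Omega_s\subset\C^n$ be given by
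\[
|z|<1,\qquad |z|^2+|w|^2<s^2,\qquad |q|^2<\tau^2(16s^2-\tau)\ \text{ whenever }\tau\le1 .
\]
This is a wedge with edge in $N_0$. For $1/2\le\tau\le1$ the third inequality follows from the second, since $|q|^2\le e^\tau|w|^2$.

At the point $\Psi^0(m,z)$ we have $p=2\cosh(\tau/2)\Re\mu$ and $q=2\sinh(\tau/2)\Im\mu$, where $\mu=e^{-i\theta/2}m$. Also $\rho|m|\le|w|\le2|m|$. It follows that
\begin{equation}\label{incl}
\Psi^0(U_{1/2}\times\Delta)\subset\Omega_2\subset\Omega_3\subset\Psi^0(U_{13}\times\Delta).
\end{equation}

The flow $T_t(z,w)=(e^{-t}z,e^{-t/2}w)$, $t\ge0$, adds $t$ to $\tau$ and fixes $\theta,\omega$. It maps $\Omega_s$ into itself and is uniformly transversal to the spherical and conical parts of the boundary. Thus the $\Omega_s$ are uniformly Lipschitz domains, and the Sobolev norms $\|\cdot\|_{j,s}$ of $H^j(\Omega_s)$ satisfy the interpolation inequalities uniformly in $s$.
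\end{nota}

\begin{lem}\label{wedge}
Let $J^\e$ be integrable almost complex structures on $\Omega_3$ such that $J^0$ is the standard one and $J^\e-J^0=O(\e\rho^\infty)$. For all sufficiently small $\e$ the following holds with respect to $J^\e$. If $g$ is a $\db$-closed $(0,1)$-form on $\Omega_3$ with bounded derivatives of all orders, then $\db u=g$ has a solution $u\in C^\infty(\overline\Omega_2)$ with
\[
\|u\|_{j,2}\le C_j\|g\|_{8j+8,3}\qquad\text{for all }j .
\]
The constants do not depend on $\e$.
\end{lem}

\pf Write $J=J^\e$. By the Newlander--Nirenberg theorem $(\Omega_s,J)$ is a complex manifold. We first show that it is Stein. Put
\[
r_1=|z|^2+|w|^2-s^2,\qquad r_2=|q|^2/\tau+\tau^2-16s^2\tau .
\]
The Hessian of $r_2$ in $(\tau,q)$ is $\frac2\tau|dq-\frac q\tau d\tau|^2+2d\tau^2$. It is uniformly positive on $\Omega_s\cap\{\tau\le1\}$, where the first two derivatives of $r_2$ are $O(1/\tau)$. So for small $\e$ both functions are strictly $J$-plurisubharmonic. Moreover $r_2<-1$ for $1/2\le\tau\le1$, and $r_2\to0$ as $\tau\to0$.

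Let $\psi$ be smooth, convex, nondecreasing, unbounded, and zero on $(-\infty,0]$. Then $-\log(-r_1)+\psi(-\log(-r_2))$, with the second term extended by zero to $\tau\ge1$, is a strictly plurisubharmonic exhaustion. Hence $\Omega_s$ is Stein.

We use the H\"ormander--Demailly theorem \cite{d} for the anticanonical bundle. It says that if a volume form $\varpi$ on a Stein manifold has positive Ricci form, then for $\db$-closed $g$ the equation $\db u=g$ has a solution with $\int|u|^2\varpi\le\int|g|^2_{\rm Ric}\varpi$. For $\varpi$ take $e^{-r_1}$ times the Euclidean volume. Its Ricci form is uniformly positive for small $\e$, and we obtain $\|u\|_{0,s}\le C\|g\|_{0,s}$.

Let $s'=s-\delta\ge2$. A point of $\Omega_{s'}$ lies at distance at least $c\delta\rho$ from the complement of $\Omega_s$. Interior elliptic estimates, summed over a Whitney covering by balls of this size, give
\begin{equation}\label{int}
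\|\rho^j\nabla^ju\|_{0,s'}\le C_j\delta^{-j}\|g\|_{j-1,s},\qquad j\ge1 .
\end{equation}

The solution $u$ may be singular on the edge. We replace it by $u'=u\circ T_t$, $0<t\le1$, and compute the error $g'=g-\db u'$ on $\Omega_{s'}$. This is again a closed $(0,1)$-form, and
\[
g'=g-T_t^*g-\tfrac i2\,T_t^*(du)\circ(J-T_t^*J).
\]
The flow preserves $J^0$ and increases $\rho$. Therefore every derivative of $J-T_t^*J$ is bounded by $C\,t\,(\rho\circ T_t)^l$, for any $l$. Also $\rho\circ T_t\ge t/2$. Together with (\ref{int}) this yields
\begin{align}
\|u'\|_{j,s'}&\le C_j(\delta t)^{-j}\|g\|_{j,s},\label{e1}\\
\|g'\|_{j,s'}&\le C_j\delta^{-j-1}\|g\|_{j,s},\label{e2}\\
\|g'\|_{0,s'}&\le C\delta^{-1}t\,\|g\|_{1,s}.\label{e3}
\end{align}

We iterate in the manner of Nash and Moser. Put $s_\nu=2+2^{-\nu}$, $t_\nu=2^{-\nu^3}$ and $g_0=g$. The step from $s_\nu$ to $s_{\nu+1}$ with $t=t_\nu$ produces $u_\nu$ and $g_{\nu+1}=g_\nu-\db u_\nu$. Let $a_{\nu,j}=\|g_\nu\|_{j,s_\nu}$.

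Fix $j$, put $l=8j+8$, and normalize $a_{0,l}=1$. By (\ref{e2}), $a_{\nu,l}\le2^{C\nu^2}$. By (\ref{e3}) and interpolation,
\[
a_{\nu+1,0}\le C\,2^{\nu-\nu^3}a_{\nu,0}^{1-1/l}a_{\nu,l}^{1/l}\le C'\,2^{-\nu^3/2}a_{\nu,0}^{1-1/l}.
\]
It follows by induction that $a_{\nu,0}\le\Gamma\,2^{-l\nu^3/4}$, provided $\Gamma\ge1$ and
\[
\Gamma^{1/l}\ge C'\sup_\nu2^{(l(\nu+1)^3-(l+1)\nu^3)/4}.
\]
Finally, (\ref{e1}) and $a_{\nu,j}\le Ca_{\nu,0}^{1/2}a_{\nu,l}^{1/2}$ give $\|u_\nu\|_{j,2}\le C\,2^{-\nu^3+C\nu^2}$. The sequence $u_\nu$ does not depend on $j$. Hence $\sum u_\nu$ converges in every $H^j(\Omega_2)$ to a solution with the required bounds. \qed

\begin{thm}\label{main}
Let $n\ge3$.
\begin{enumerate}
\item[(1)] The phase of any system of data is well defined and smooth. If it is nondegenerate, it is a Bourgain phase.
\item[(2)] Nondegeneracy is an open condition on $(h,\chi,m_0)$. It holds for $h=0$, $\chi=\chi_Q$.
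\item[(3)] Every smooth Bourgain phase is equivalent to the phase of a system of data. For any given $r$ one can take $h$ arbitrarily small in $C^r$.
\item[(4)] Two systems with nondegenerate phases give equivalent phases if and only if one is isomorphic to the other or to its conjugate.
\end{enumerate}
\end{thm}

\pf We begin with (1). For $(m,z)\in M\times\cD$ define
\begin{align*}
D_{m,z}&=\{X\in T_mM\otimes\C:\ Xf_m(z)\in\C\,\p_zf_m(z)\},\\
\widehat D_{m,z}&=\{(X,c)\in(T_mM\oplus\R)\otimes\C:\ (Xf_m,XF_m+c)(z)\in\C\,\p_z(f_m,F_m)(z)\}.
\end{align*}
For $h=0$ the first space is $\{dm+z\,d\bar m=0\}$. So for small $\e_0$ it has dimension $k$, depends holomorphically on $z$, and satisfies $D_{m,1}\cap D_{m,-1}=0$. The second space projects isomorphically onto the first.

The boundary of $(f_m,F_m)$ lies in the maximally totally real submanifold $\{(x,c+i\chi(x)):x\in N,\ c\in\R\}$ of $\C^{n+1}$. Hence for $|z|=1$ both spaces are complexifications of real spaces, for which we keep the same notation. By Schwarz reflection they extend, for fixed $m$, to isomorphic holomorphic subbundles of trivial bundles over the Riemann sphere.

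By continuity their degree is $-k$, as for $h=0$. By the Birkhoff--Grothendieck theorem they split as $\bigoplus\mathcal O(-d_a)$ with $d_a\ge0$ and $\sum d_a=k$. A trivial summand would give a nonzero vector lying in all $D_{m,z}$. So every $d_a$ equals 1. For any real projective parameter $\lambda$ on $\p\Delta$ we conclude that
\begin{equation}\label{span}
D_{m,z}=\operatorname{span}(X_a+\lambda Y_a),\qquad \widehat D_{m,z}=\{(X,-\vartheta(X)):X\in D_{m,z}\},
\end{equation}
where $X_a,Y_a$ form a real basis of $T_mM$ and $\vartheta$ is a real covector independent of $z$. The points $z=\pm1$ determine $\vartheta$, so it is a smooth 1-form on $M$.

Let $\pi(m,z)=f_m(z)$ and $F(m,z)=F_m(z)$ on $M\times\p\Delta$. The map $\pi$ is a submersion to $N$. The tangent spaces of its fibres project isomorphically onto the $D_{m,z}$, and (\ref{span}) says that
\begin{equation}\label{dF}
dF=\vartheta\quad\text{on every fibre of }\pi .
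\end{equation}

Choose coordinates $\xi$ on $\Sigma$. For $m$ near $m_0$ let $y(m)$ be the point where the circle meets $\Sigma$. Let $\xi(m)$ be its coordinates and $s(m)$ the value of $\Re F_m$ there. The kernel of $d\xi$ is the plane $D_{m,z}$ with $f_m(z)=y(m)$. Different planes of the pencil (\ref{span}) are transversal. Hence $(\pi,\xi)$ is a local diffeomorphism of $M\times\p\Delta$ onto a neighbourhood of $(x_0,y_0)$, and $\phi$ is well defined and smooth.

By (\ref{dF}) the form $\vartheta-ds$ vanishes on the fibres of $\xi$. Thus
\begin{equation}\label{theta}
\vartheta=ds+v\cdot d\xi
\end{equation}
for some functions $v_a$ on $M$. Restricting (\ref{theta}) to $\pi^{-1}(x)$ and using (\ref{dF}) again, we get $\nabla_\xi\phi=v$. So $\phi$ is nondegenerate exactly when $(\xi,v)$ are coordinates on $M$, that is, when $d\vartheta$ is nondegenerate at $m_0$.

In this case the $\phi$-curves are arcs of circles, and the plane $D_{m,z}$ at $x=f_m(z)$ is $\{dv=H\,d\xi\}$. Choose $\lambda$ equal to $\infty$ at $y(m)$. Then the $Y_a$ span $\{d\xi=0\}$, and (\ref{span}) takes the form $H=A+\lambda B$ with $B$ invertible. By Remark \ref{r1} this proves (1).

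The form $d\vartheta$ depends continuously on $(h,\chi)$. For $h=0$, $\chi=\chi_Q$ it equals $\sum dv_a\wedge d\xi_a$ in the variables of Remark \ref{flat}. This proves (2).

\medskip
We divide the proof of (3) into four steps.

\smallskip\noindent{\it Step 1. The lift.}
Let $\phi$ be a Bourgain phase at $(x_0,0)$, and take $A,B,\lambda$ from Remark \ref{r1}. Subtracting $\phi(x_0,\xi)$, we may assume that $v=0$ and $A=0$ at the base point. Let $Q$ be the value of $B$ there. The functions $(\xi,v,\lambda)$ are coordinates on the $(x,\xi)$-space. In these coordinates the commuting fields $\p/\p\xi_a$, taken at fixed $x$, have the form (\ref{lax}). Lemma \ref{interp} extends them to all $\lambda\in\C$.

For the phase $\phi^\e(x,\xi)=\e^{-2}\phi(x,\e\xi)$ the coefficients become $A(\e\xi,\e v)$, $B(\e\xi,\e v)$ and $\e P_a(\e\xi,\e v,\lambda)$. From now on $L_a$ denotes these rescaled fields. They are defined over any fixed ball for small $\e$, are smooth in $\e$, and equal $L_a^0$ at $\e=0$.

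Pass to the variables (\ref{cayley}). Since $\p_\lambda=\frac{(1-z)^2}{2i}\p_z$, the fields $K_a=(1-z)L_a$ are polynomial in $z$. The complex distribution
\[
\V=\operatorname{span}(K_1,\dots,K_k,\p_{\bar z})
\]
on $\overline U_{15}\times\cD$ is involutive. The form $\sum dv_a\wedge d\xi_a$ vanishes on it, because $A$ and $B$ are symmetric.

Modulo $\p_z$ we have $K_a=(1-z)X_a+i(1+z)Y_a$, where $X_a=\p_{\xi_a}+\sum A_{ab}\p_{v_b}$ and $Y_a=\sum B_{ab}\p_{v_b}$ form a real frame. So the generators of $\V$ together with their conjugates have a determinant comparable in absolute value to $\rho^k$. In particular $\V$ defines a complex structure for $|z|<1$.

For $z=e^{i\theta}$ the field $ie^{-i\theta/2}K_a=2\sin(\theta/2)L_a$ equals, modulo $\p_{\bar z}$, a real field $R_a$ tangent to the boundary. The $R_a$ are defined up to a common sign, and they span a foliation of dimension $k$.

\smallskip\noindent{\it Step 2. Approximate first integrals.}
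For $\e=0$ the leaves are the fibres of $\Psi^0$. They are affine planes, and each meets $S=\{|z|=1,\ m=z\bar m\}$ once and transversally. Thus the flows $\exp(\sum c_aR_a)$, started on $S$, identify a vector bundle over $S$ with $\C^k\times\p\Delta$. For small $\e$ the same flows map a fixed compact part of this bundle diffeomorphically onto a neighbourhood of $\overline U_{15}\times\p\Delta$, and they send its fibres into leaves.

Extend $\Psi^0|_S$ to be constant on these fibres. Extend $F^0|_S$ by integrating along them the form $v\cdot d\xi$, which is closed on the leaves. We obtain a submersion $\pi^\e$ to $N_0$ and a function $F^\e$ with $\Im F^\e=\chi_Q\circ\pi^\e$. Both are smooth in $\e$, and they equal $\Psi^0$ and $F^0$ at $\e=0$.

By Borel's lemma a smooth function of $(\e,m,e^{i\theta})$ has a smooth extension to $z\in\cD$ whose $\bar z$-derivative vanishes to infinite order on $|z|=1$. Apply this to $(\pi^\e-\Psi^0)/\e$ and $(F^\e-F^0)/\e$. We get extensions $\Psi^\e=\Psi^0+O(\e)$ of $\pi^\e$ and $F^\e=F^0+O(\e)$.

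The functions $K_a\Psi^\e$ and $K_aF^\e-(1-z)v_a$ vanish on $|z|=1$. Their $\bar z$-derivatives vanish there to infinite order, since $[K_a,\p_{\bar z}]=0$. Hence the functions themselves vanish to infinite order. They are also zero at $\e=0$. Therefore
\begin{equation}\label{approx}
d\Psi^\e|_\V=O(\e\rho^\infty),\qquad (dF^\e-v\cdot d\xi)|_\V=O(\e\rho^\infty).
\end{equation}

\smallskip\noindent{\it Step 3. Exact first integrals.}
Write $\Psi^\e=(z',w')$ and put
\[
\Theta^\e=(\Psi^0)^{-1}\circ\Psi^\e=\Bigl(\frac{w'-z'\bar w'}{1-|z'|^2},\ z'\Bigr).
\]
The numerator and the denominator vanish on $|z|=1$, because $\pi^\e$ takes values in $N_0$. They are thus smooth multiples of $1-|z|^2$, with quotients $m$ and $1$ at $\e=0$. So $\Theta^\e$ is smooth on $\overline U_{15}\times\cD$, equals $\Id+O(\e)$, and changes $\rho$ by a factor close to 1.

For small $\e$ it is an embedding, since its domain is convex. The image of $U_{15}\times\Delta$ meets $U_{14}\times\Delta$ in a nonempty open and closed subset, hence contains it. By (\ref{incl}), $\Psi^\e$ maps $U_{15}\times\Delta$ diffeomorphically onto a set containing $\Omega_3$. Its Jacobian is comparable to $\rho^k$, and each derivative of its inverse is bounded by a power of $1/\rho$.

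Let $E$ and $E'$ be the $n\times n$ matrices obtained by applying the generators of $\V$ to $\Psi^\e$ and to $\overline{\Psi^\e}$. By Step 1 and the Jacobian estimate,
\[
\left|\det\begin{pmatrix}E'&E\\ \overline E&\overline{E'}\end{pmatrix}\right|\ge c\rho^{2k}.
\]
As $E=O(\e\rho^\infty)$, it follows that $|\det E'|\ge c'\rho^k$ and $(E')^{-1}E=O(\e\rho^\infty)$. Thus $\Psi^\e_*\V$ is the $(0,1)$-bundle of a structure $J^\e$ as in Lemma \ref{wedge}.

Transported to $\Omega_3$, the forms (\ref{approx}) are $\db$-closed $(0,1)$-forms and are still $O(\e\rho^\infty)$. Lemma \ref{wedge} writes them as $-\db u$ and $-\db u_*$, where $u:\overline\Omega_2\to\C^n$ and $u_*:\overline\Omega_2\to\C$ are $O(\e)$ in every $C^r$. By (\ref{incl}) the maps
\[
\Psi=(\Id+u)\circ\Psi^\e,\qquad F=F^\e+u_*\circ\Psi^\e
\]
are defined and smooth on $U_{1/4}\times\cD$. They satisfy
\begin{equation}\label{exact}
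d\Psi|_\V=0,\qquad (dF-v\cdot d\xi)|_\V=0 .
\end{equation}
In particular they are holomorphic in $z$.

\smallskip\noindent{\it Step 4. Recovering the phase.}
The image of $N_0\cap\{|p|\le3/2\}$ under $\Id+u$ contains the graph over $\{|p|\le1\}$ of a function $h$, which is $O(\e)$ in every $C^r$. Define $\chi$ on this graph by $\chi\circ(\Id+u)=\chi_Q+\Im u_*$. Cut off $h$ and $\chi$ in $\{|p|>1/2\}$, and fix a small $\e>0$.

For $m$ near $0$ the map $\Psi(m,\cdot)$ is attached to $N_h$ and is $C^2$-close to $(z,0)$. By the uniqueness in Lemma \ref{discs}, it is one of the discs of $N_h$ composed with an automorphism of $\Delta$. On the boundary $\Im F=\chi\circ\Psi$. So we may use $\Psi$ and $F$ in (\ref{formula}).

The boundary map $\pi=(\Id+u)\circ\pi^\e$ is a submersion whose fibres are leaves. The set $\{z=1\}$ consists of the leaves $\xi={\rm const}$. Its image is therefore a hypersurface $\Sigma$ with coordinates $\xi$, transversal to the circles. By (\ref{exact}), $\Re F(m,1)$ is a function $\beta(\xi)$.

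Near $m=0$, $z=-1$, where $\lambda=0$, the leaves are the sets $x={\rm const}$. So $x$ gives coordinates on $N_h$ near $\pi(0,-1)$. By (\ref{exact}), $L_a(\phi^\e-\Re F)=0$ there, and $\phi^\e-\Re F$ is a function $\alpha(x)$.

Let $(m,z)$ be the point corresponding to $(x,\xi)$. The boundary of $\Psi(m,\cdot)$ passes through the point $x$ of $N_h$ at $z$, and through the point $\xi$ of $\Sigma$ at $1$. We have shown that
\[
\phi^\e(x,\xi)=\Re F(m,z)-\Re F(m,1)+\alpha(x)+\beta(\xi).
\]
Replacing $\chi$ by $\e^2\chi$ we obtain data for $\phi$. This proves (3).

\medskip
It remains to prove (4). For isomorphic data, the difference $F'-F$ on corresponding discs is, up to a real constant, the holomorphic extension in Definition \ref{d4}. Hence $\phi'(\kappa x,\kappa y)=\phi(x,y)+e(x)-e(y)$.

Conversely, let $\phi'=\phi+\alpha(x)+\beta(\xi)$ in suitable coordinates. The coordinates $(x,\xi)$ identify open parts of $M\times\p\Delta$ and $M'\times\p\Delta$. The two phases have the same curves, so this identifies $M$ with $M'$ near the base points, with $v'=v+\nabla\beta$. Comparing the expressions $A+\lambda B$ for $H$ and for $H'=H+\nabla^2\beta$, we see that $\lambda'$ is an affine function of $\lambda$ for each $m$. Thus $z'$ is a M\"obius function of $z$ which takes the parameter of $y(m)$ to that of $y'(m)$. Passing to conjugate data if necessary, we may assume that it preserves $\Delta$. Reparametrize the discs $f'$ so that $z'=z$.

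The equation $Xf_m+\ell(X)\p_zf_m=0$ defines a linear functional $\ell$ on $D_{m,z}$, holomorphic in $z$. For $|z|=1$ it describes the tangent space of the fibre of $\pi$. The pairs $(D,\ell)$ and $(D',\ell')$ agree on an arc of $\p\Delta$, hence on all of $\cD$. So $\pi$ and $\pi'$ have the same fibres near $\{m_0\}\times\p\Delta$. Both maps embed this circle, and therefore $\pi'=\kappa\circ\pi$ for a diffeomorphism germ $\kappa$. It matches $x_0,y_0,\Sigma$ with their counterparts.

By (\ref{dF}) and (\ref{theta}), the function $F'-F-(s'-s+\beta)$ is constant on these fibres. It is holomorphic in $z$, and its imaginary part on the boundary is $(\chi'\circ\kappa-\chi)\circ\pi$. Its real part supplies $e$. \qed

\section{Application to algebraic approximation}

\begin{thm}\label{alg}
On some neighbourhood of its base point, every smooth Bourgain phase is a $C^\infty$ limit of Bourgain phases which are real-analytic algebraic functions.
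\end{thm}

\pf Take data for $\phi$ with $h$ very small in $C^4$. Let $Z=N_0\cap\{|p|\le1\}$, and let $\iota=\Id+ih:Z\to N_h$ in the coordinates $(\zeta,\omega)$. We first show that $\iota$ is a $C^\infty$ limit of birational maps of $\C^n$ which are biholomorphic near $Z$. For this we adapt the method of Anders\'en--Lempert \cite{al} and Forstneri\v c--Rosay \cite{fr}.

By approximation we may assume that for $|p|\le3$ the function $h$ is a polynomial in $p$ and $e^{\pm i\theta/2}$. Then the maps $\Phi_t=\Id+ith$, $0\le t\le1$, are biholomorphic near $N_0\cap\{|p|\le3\}$.

The domain $W=\{|(\tau,q)|<1,\ |p|<3\}$ is a sublevel set of a plurisubharmonic exhaustion of $\C^*\times\C^k$, so it is Runge there. Since $h$ is small, the function $|(\tau,q)-th(\theta,p)|^2$ is plurisubharmonic on $W$. Hence for small $\eta>0$ the compact sets
\[
Z_t=\{|(\tau,q)-th(\theta,p)|\le\eta,\ |p|\le2\}
\]
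are holomorphically convex in $\C^*\times\C^k$. For small $\eta$ the velocity field $\dot\Phi_t\circ\Phi_t^{-1}$ is holomorphic near $Z_t$. By the Oka--Weil theorem it is a uniform limit on $Z_t$ of fields polynomial in $z^{\pm1},w$. Subdividing $[0,1]$ and using Gronwall's inequality, we approximate $\Phi_1$ uniformly near $Z$ by compositions of flows of such fields.

Put $w_0=z$ and $\p_a=\p/\p w_a$. A monomial field can be written as $g_1g_2\p_a$, where $g_1$ does not depend on $w_a$ and $g_2$ is a power of $w_a$. For $b\ne a$ we have the identity (cf.\ \cite{kk})
\[
g_1g_2\p_a=[g_1\p_a,\ w_bg_2\p_b]-[w_bg_1\p_a,\ g_2\p_b].
\]
For each of the four fields $Y$ on the right, the map $\Id+tY$ changes one coordinate by an affine substitution, so it is birational. By Euler's method and the product formulas for sums and brackets, compositions of these maps approximate the flow of any field polynomial in $z^{\pm1},w$. We get birational maps $\Gamma$ converging to $\Phi_1$ uniformly near $Z$. The Cauchy estimates give the convergence in $C^\infty(Z)$.

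Now replace the relevant part of $N_h$ by $N'=\Gamma(Z)$, and $\chi$ by the restriction $\chi'$ of a real polynomial on $\R^{2n}$ close to it. On $N_0$ we have $(\bar z,\bar w)=(1/z,w/z)$. Since $\Gamma$ is birational, on $N'$ we have $(\bar z,\bar w)=R(z,w)$ for a rational map $R$ whose denominators do not vanish on $N'$.

For a disc $f_m$ of $N'$, the map $\overline{f_m(1/\bar z)}$ is holomorphic for $|z|>1$, including $\infty$, and is continued to $\Delta$ by $R\circ f_m$. So $f_m$ is rational. By the argument principle the number of zeros in $\Delta$ of the denominators of $R\circ f_m$ does not depend on $m$. The degree of $f_m$ is therefore bounded. Next, $\chi'\circ f_m$ agrees on $\p\Delta$ with a rational function $c_m$ of bounded degree. The relation $F_m(z)=\overline{F_m(1/\bar z)}+2ic_m(z)$ shows that $F_m$ is also rational of bounded degree.

The conditions characterizing $f_m$ and $F_m$ in Definitions \ref{d2} and \ref{d3} are thus semialgebraic conditions on finitely many coefficients, by the Tarski--Seidenberg theorem.

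The variables $x$ and $\xi$ parametrize parts of $N_h$ through $\iota$ composed with smooth maps into $N_0$. Replace $\iota$ by $\Gamma$, and these maps by close smooth semialgebraic ones. Replace $\alpha(x)$ and $\beta(\xi)$ by close polynomials. Formula (\ref{formula}) now gives smooth semialgebraic functions, and such functions are analytic and algebraic \cite[Ch.~8]{bcr}. By Lemma \ref{discs} and the inverse function theorem they converge to $\phi$ in $C^\infty$ on a fixed neighbourhood. Eventually they are nondegenerate there, so they are Bourgain phases by Theorem \ref{main}(1). \qed

\section{Application to Finsler geometry}

By a germ of a Finsler metric we mean its germ at a nonzero tangent vector. It has scalar flag curvature if, along every geodesic, the Jacobi operator on the normal space is a multiple of the identity.

Let $N$ and $\chi$ be as in Definition \ref{d3}. Every direction close to that of a circle is tangent to exactly one nearby circle. Indeed, by (\ref{span}) the normal variation of a circle along $\sum c_a(X_a+\lambda_0Y_a)$ is $(\lambda_0-\lambda)\sum c_aY_a$ modulo $D_{m,z}$. It has a simple zero at $\lambda_0$, so the inverse function theorem applies. We may therefore define a positively homogeneous function of degree 1 on an open cone in $TN$ by
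\[
\F_\chi\bigl(\p_\theta f_m(e^{i\theta})\bigr)=\p_\theta\Re F_m(e^{i\theta}).
\]
The right side is the inward normal derivative of the harmonic extension of $\chi\circ f_m$.

\begin{thm}\label{fin}
A germ of a smooth Finsler metric in dimension $n\ge3$ has scalar flag curvature if and only if it is isometric to a germ of $\F_\chi+d\alpha$ for some $N_h$ and some smooth functions $\chi,\alpha$ on $N_h$. Its geodesics are then arcs of circles.
\end{thm}

\pf Let $\Lambda_t$ be the space of normal Jacobi fields along a geodesic which vanish at time $t$. We claim that the Jacobi operator $\mathcal R$ is scalar if and only if $\Lambda_t=\operatorname{span}(X_a+\lambda(t)Y_a)$ for a basis $X_a,Y_a$ of the normal Jacobi fields and a regular parameter $\lambda$.

If $\mathcal R$ is scalar, multiply a parallel frame by two independent solutions of the scalar Jacobi equation. Conversely, write the fields as matrices $X(t),Y(t)$ in a parallel frame. Then $X=-\lambda Y$, and $Y$ is invertible. The Jacobi equations for $X$ and $Y$ give $2\dot\lambda\dot Y+\ddot\lambda Y=0$. So $Y$ is a scalar function times a constant matrix, and $\mathcal R=-\ddot YY^{-1}$ is scalar.

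Let $\F$ have scalar flag curvature. Choose a hypersurface $\Sigma$ with coordinates $\xi$, crossing the base geodesic transversally a little before the base point. Let $\phi(x,\xi)$ be the length of the nearby geodesic from $\xi\in\Sigma$ to $x$. By the first variation formula, $-v$ is the initial momentum restricted to $T\Sigma$. So $(\xi,v)$ are coordinates on the space of geodesics, $\phi$ is nondegenerate, and its curves are the geodesics.

The planes $\{d\xi=0\}$ and $\{dv=H\,d\xi\}$ are the spaces $\Lambda_t$ at the two ends. Hence (\ref{pencil}) holds, and $\phi$ is a Bourgain phase. Apply the proof of Theorem \ref{main}(3) with $G$ pointing forward, so that $\theta$ increases along geodesics. Differentiating the resulting formula for $\phi$ along a geodesic gives $\F=\F_\chi+d\alpha$.

Conversely, let $\F=\F_\chi+d\alpha$ be a Finsler metric. Complete $N,\chi$ to a system of data with phase $\phi$. Let $G(x,\xi)$ be a positive tangent vector at $x$ of the circle through $x$ and $\xi\in\Sigma$. Then $\F(G)=d_x(\phi+\alpha)(G)$. Differentiate this in $\xi$ and use $Gv=0$. Since $G$ and the $\p_{\xi_a}G$ span $T_xN$, the fibre derivative of $\F$ is
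\begin{equation}\label{leg}
\F'(G)=d_x(\phi+\alpha).
\end{equation}
Thus each $\phi(\cdot,\xi)+\alpha$ solves the eikonal equation of $\F$ and has gradient proportional to $G$. Its gradient lines, which are arcs of circles, are therefore geodesics. They realize all nearby directions, so $M$ is locally the space of geodesics and $\Lambda_t=D_{m,z}$. By (\ref{span}) and the claim, the flag curvature is scalar. \qed

\begin{rem}\rm
Differentiating (\ref{leg}) once more gives $\F''(\p_{\xi_a}G,\p_{\xi_b}G)=-GH_{ab}$. So all $(h,\chi)$ close to $(0,\chi_Q)$, with $Q$ negative definite, produce Finsler metrics, once $\alpha$ is chosen to make $\F$ positive.
\end{rem}

\end{document}
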